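\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Ricci-Flat Collapse and Nonexistence of Manifold Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
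A collapsed limit of manifolds with a lower Ricci curvature bound may contain no open set which is a topological manifold. We show that this can still happen when the manifolds are exactly Ricci flat.

For each $n\geq 44$ and $\epsilon>0$ we build compact Ricci-flat $n$-manifolds with boundary which converge to an $(n-2)$-rectifiable space $X_\epsilon$, within $\epsilon$ of the Euclidean unit ball, such that $H_{n-4}(U)$ is infinitely generated for every nonempty open $U\subseteq X_\epsilon$. The average of $|\Rm|^p$ can be kept small for any given $p<(n-3)/2$. Topologically, $X_\epsilon$ is a ball with a dense family of tubes removed.

The tubes are bounded by the horizons of thin Riemannian black strings. We prove an exact gluing theorem for such strings along geodesics of a weighted metric, and then use strings as mirrors to steer these geodesics into any prescribed open set.
\end{abstract}

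\maketitle
\tableofcontents

\section{Introduction}

We start by recalling what is known about the local structure of measured Gromov--Hausdorff limits
\begin{equation}
(M^n_j,g_j,\nu_j,p_j)\to (X,d,\nu,p)\,,\qquad \Ric_{g_j}\geq\lambda\,,
\end{equation}
where $\nu_j$ is the normalized volume. By Cheeger--Colding \cite{CC} and Colding--Naber \cite{CoN}, the space $X$ is rectifiable of a single dimension. This describes $X$ only up to sets of measure zero, and it leaves open whether any open piece of $X$ is a manifold.

Without collapse, an open dense subset of $X$ is a manifold \cite{CC}. If the $M_j$ are also Einstein, then $X$ is smooth away from a set of codimension four \cite{ChN}. With collapse, a limit of rectifiable dimension two is still a surface, by Bru\`e--Deng \cite{BD}. In general, however, Hupp--Naber--Wang \cite{HNW} answered a question of Naber \cite[Open Problem 3.4]{Na} by constructing limits with no manifold point. Zhou found such limits in rectifiable dimension three, by removing a dense family of balls \cite{Zh1}, and later found examples in which all $M_j$ are diffeomorphic \cite{Zh2}.

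These constructions use warped products with small round $2$-spheres. The Ricci curvature along the spheres tends to $+\infty$, and the freedom to add positive curvature is used at every step. The Einstein equation allows no such freedom, and it does force regularity in some collapsed situations: see Cheeger--Tian \cite{CT} in dimension four, and Naber--Zhang \cite{NZ} under a hypothesis on local fundamental groups. Zhou \cite{Zh2} asks, globally and in a local version, when a limit of Einstein metrics with an $L^p$ curvature bound on a fixed manifold must contain an open manifold.

\subsection{Main Result on Topological Structure}

Our result is that the Einstein equation does not produce a single manifold point, even when the curvature is small in $L^p$.

\begin{theorem}\label{t:main}
Let $n\geq 44$, $1\leq p<\frac{n-3}{2}$ and $\epsilon>0$. There are compact connected Ricci-flat $n$-manifolds with boundary $(M_j,g_j,\nu_j)$, with $\nu_j$ the volume normalized to mass one, which converge in the measured Gromov--Hausdorff sense to a space $(X_\epsilon,d,\nu)$ such that:
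\begin{enumerate}
\item $X_\epsilon$ is $\epsilon$-close to the closed unit ball of $\R^{n-2}$, and there are $p_j\in M_j$ with $d(p_j,\partial M_j)>1-\epsilon$,
\item $X_\epsilon$ is $(n-2)$-rectifiable,
\item $\int_{M_j}|\Rm|^p\,d\nu_j<\epsilon$,
\item for every nonempty open $U\subseteq X_\epsilon$, the image of $H_{n-4}(U)\to H_{n-4}(X_\epsilon)$ has infinite rank. In particular, no nonempty open subset of $X_\epsilon$ is a topological manifold, with or without boundary.
\end{enumerate}
\end{theorem}

Rectifiability is meant as in \cite{CC}: up to a $\nu$-null set, $X_\epsilon$ is a countable union of sets bi-Lipschitz to subsets of $\R^{n-2}$, on which $\nu$ is absolutely continuous. The theorem is local. By (1) it concerns Ricci-flat balls of a definite radius, which is the setting of the local regularity theory, but the $M_j$ are not complete manifolds without boundary. We do not bound their topology, and the number $44$ only reflects our estimates.

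The basic surgery uses the Riemannian Schwarzschild metric, as in Anderson's almost Ricci-flat examples \cite{An1}. It makes a hole in the limit, as in \cite{Zh1}. The following heuristic, which is not used in the proofs, explains the shape of our holes. A small round hole must sit where the gravitational force vanishes, and this fails near any earlier hole. A string can hang in a gravitational field, held up by its tension. Its equilibrium equation is the static blackfold equation of \cite{EHNO,CE}, which is the geodesic equation of a weighted metric.

Two difficulties remain. The first is to turn an approximate string into an exact one. Related gluings along geodesics appear in \cite{MP,Hi}. As in \cite{MP}, the linearized operator has modes which oscillate rapidly along the curve; here they are the Gregory--Laflamme modes \cite{GL}. We integrate them from one end of the string, and we use high codimension to make all other interactions negligible. The second difficulty is that earlier strings may trap geodesics, while the Einstein equation forbids any local change of the metric. We overcome it by reflecting geodesics off further strings.

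\begin{question}
Is there a limit of closed Einstein manifolds, or of complete Ricci-flat manifolds, with no manifold point?
\end{question}

\begin{question}
What is the least $n$ for which a limit as in Theorem \ref{t:main} exists?
\end{question}

\section{Geometric Outline of Construction}

Throughout, $k:=n-4\geq 40$ and $\D$ is the closed unit ball of $\R^{k+2}$. The manifolds $M_j$ will carry $T^2$-actions with small orbits. Most of the work takes place on the orbit space.

\begin{definition}[Static Space]
A static space $\cS=(B,g,f)$ consists of the following data, all of which extend to a neighborhood of $\D$.
\begin{enumerate}
\item A set $B$, obtained from $\D$ by removing finitely many open tubes with disjoint closures. Each tube surrounds an embedded arc which meets $\partial\D$ only at its ends, transversally. The lateral boundaries of the tubes are the \emph{horizons}, and $B^\circ$ is their complement in $B$. We call $B\cap\partial\D$ the \emph{outer boundary}, and points of $B^\circ\setminus\partial\D$ \emph{interior points}.
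\item A metric $g$ and a function $f>0$ on $B^\circ$ such that $\bar g:=g+f^2d\tau^2$ is Ricci flat on $B^\circ\times\R$.
\item For each horizon $H$ a period $\ell_H$ such that, with $\tau$ taken modulo $\ell_H$, the metric $\bar g$ extends smoothly over $H\times\{0\}\subseteq H\times\R^2$, where $\tau$ rotates $\R^2$. The projection of this \emph{local model} to $\D$ is smooth and transverse to $\partial\D$.
\end{enumerate}
We give $B$ the length distance $d$ of $g$ and the measure $\nu=f\,dv_g$.
\end{definition}

Different horizons have different periods, so the local models do not fit into one manifold. This is harmless, since all our tensors will be invariant under translation and reflection of $\tau$. Their regularity near a horizon is measured in the local model, and integrals are taken against $\nu$.

\begin{definition}[Chords and Hull]
A \emph{geodesic} always means a unit speed geodesic of $\hat g:=f^{2k}g$ in $B^\circ$. Consider embedded geodesic segments which meet $\partial\D$ at most at their ends, and transversally. Such a segment is a \emph{chord} if both ends lie on $\partial\D$, and a \emph{side} if it has no pair of conjugate points.

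Put $Z_0=\emptyset$. Let $Z_{i+1}$ be the set of points which lie, not as an end, on a side whose ends are both in $Z_i\cup\partial\D$. These sets are open and increasing. Their union is the \emph{hull}, and $\cS$ is \emph{full} if the hull contains every interior point.
\end{definition}

\begin{definition}[Small Surgery]\label{d:small}
A static space $\cS'$ is an \emph{$\eta$-small surgery} on $\cS$ if $B'$ is obtained from $B$ by removing one more tube and:
\begin{enumerate}
\item $B'$ is $\eta$-dense in $B$, and $(1-\eta)d\leq d'\leq d+\eta$ on $B'$,
\item $d'(z,\cdot)\leq(1+\eta)d(z,\cdot)$ for all $z\in B'$ outside a set $Q$ with $\nu(Q)\leq\eta$,
\item $\|\nu'-\nu\|\leq\eta$ in total variation, and $\|\Rm_{\bar g'}\|_{L^p(\nu')}\leq\|\Rm_{\bar g}\|_{L^p(\nu)}+\eta$.
\end{enumerate}
\end{definition}

Let $\cS_0$ be $\D$ with the flat metric and $f=1$, which is full. Put $\eta_j=2^{-j}\eta$, where $\eta>0$ is small depending on $\epsilon$, $n$ and $p$. We will construct static spaces $\cS_j$ with the following properties.
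\begin{enumerate}
\item[(I1)] Each $\cS_j$ is full.
\item[(I2)] $\cS_j$ is an $\eta_j$-small surgery on $\cS_{j-1}$.
\item[(I3)] Every open subset of $\D$ which meets $\bigcap_jB_j$ contains cross sections $S^k$ of infinitely many horizons.
\end{enumerate}
The next lemma, proved in Section \ref{ss:torus}, returns us to smooth manifolds.

\begin{lemma}\label{l:torus}
Every static space $(B,d,\nu/\nu(B))$ is a measured Gromov--Hausdorff limit of compact Ricci-flat $n$-manifolds with boundary. Their boundaries converge to the outer boundary, and their averages of $|\Rm|^p$ converge to that of $\bar g$.
\end{lemma}

\subsection{Proving Theorem \ref{t:main} given the Inductive Spaces $\cS_j$}

Let $X_\epsilon:=\bigcap_jB_j$. In this subsection $\nu_j$ denotes the measure of $\cS_j$. By (I2), the distances $d_j$ converge uniformly on $X_\epsilon$ to a function $d\geq(1-\eta)d_0$. This function is continuous for the Euclidean topology, so it is a distance which induces that topology on the compact set $X_\epsilon$. Passing successively to nearby points of $B_{j+1},B_{j+2},\dots$ shows that $X_\epsilon$ is $2\eta_j$-dense in $B_j$. The measures $\nu_j$ converge in total variation to a measure $\nu$ on $X_\epsilon$, which is absolutely continuous for Lebesgue measure. Thus $(B_j,d_j,\nu_j)\to(X_\epsilon,d,\nu)$. Lemma \ref{l:torus} and a diagonal choice give the manifolds $M_j$, and (1) and (3) hold if $\eta$ is small.

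Let $Q_i$ be the exceptional set of the $i$-th surgery. On $X_\epsilon\setminus\bigcup_{i>j}Q_i$ the distances $d$ and $d_j$ are comparable. Away from the horizons of $B_j$, which are null, $d_j$ is locally comparable to $d_0$. Since $\nu(Q_i)\leq 3\eta_i$, these sets exhaust $X_\epsilon$ up to a null set. This proves (2).

Finally, let $U\subseteq X_\epsilon$ be open and nonempty. Horizons are never removed, so by (I3) the set $U$ contains cross sections of the horizons around any number of distinct arcs $\gamma_1,\dots,\gamma_m$. These spheres form a basis of $H_k(\D\setminus\bigcup\gamma_i)=\Z^m$. Since $X_\epsilon\subseteq\D\setminus\bigcup\gamma_i$, they are independent in $H_k(X_\epsilon)$. This proves (4), because a manifold contains contractible open sets. \qed

\subsection{Steps 1 and 2: Gluing in a String}

Our model is the Riemannian Schwarzschild manifold $N=\R^2\times S^k$ and its product with a line:
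\begin{equation}
g_N=\Theta\,d\tau^2+\Theta^{-1}dr^2+r^2g_{S^k}\,,\qquad \Theta=1-r^{1-k}\,,\qquad (\cN,g_\cN)=(\R\times N,\,dt^2+g_N)\,.
\end{equation}
Here $r\geq1$, and $\tau$ has period $4\pi/(k-1)$. We view $r$ and $S^k$ as polar coordinates for $y\in\R^{k+1}$. For a tensor on $\cN$, the notation $T=O(\phi)$ means $|\nabla^iT|\leq C_i\,r^{-i}\phi$ for all $i$, with $C_i$ independent of the parameter $\mu$ below.

Along a curve in $B^\circ$ we use Fermi coordinates $(s,x)\in\R\times\R^{k+1}$ for the metric $f^{-2}g$, with $s$ the arclength and a parallel normal frame. We write $e^{a(s)}$ for the value of $f$ on the curve. The rescaled coordinates $t=s/\mu$, $y=x/\mu$ and $\tau/\mu$ identify the region $|x|\geq\mu$ with a part of $\cN$. We denote the last coordinate again by $\tau$.

\begin{lemma}[Inductive Steps 1 and 2]\label{l:surgery}
Let $\gamma$ be a chord of a static space $\cS$. For small $\mu>0$ there are curves $\gamma_\mu\to\gamma$, converging smoothly, and static spaces $\cS_\mu$, with $B_\mu$ obtained by removing the tube $|x|<\mu$ around $\gamma_\mu$, such that:
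\begin{enumerate}
\item $\bar g_\mu\to\bar g$ in $C^2$ on compact sets away from $\gamma$, the old horizons included,
\item on a fixed tube $|x|\leq\delta_0$ we have, with two derivatives,
\[
\mu^{-2}\bar g_\mu=e^{2a}\big(g_\cN+O(\mu r)\big)\,,\qquad\text{and}\qquad \mu^{-2}(\bar g_\mu-\bar g)=O(r^{1-k}+\mu^3)\quad\text{for }r\geq2\,,
\]
\item for any $\eta>0$, the space $\cS_\mu$ is an $\eta$-small surgery on $\cS$ once $\mu$ is small.
\end{enumerate}
\end{lemma}

Step 1 builds an approximate solution, and Step 2 corrects it to an exact one.

\subsection{Step 3: Steering Chords and Constructing the $\cS_j$}

\begin{lemma}[Inductive Step 3]\label{l:steer}
Let $\cS$ be full.
\begin{enumerate}
\item The spaces $\cS_\mu$ of Lemma \ref{l:surgery} are full for small $\mu$.
\item Let $O$ be a nonempty open set of interior points. After finitely many surgeries as in Lemma \ref{l:surgery}, there is a chord which meets $O$. At each surgery, any sufficiently small $\mu$ may be used.
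\end{enumerate}
\end{lemma}

List a countable basis of open sets of $\D$, with each member repeated infinitely often, and treat the members in order. If a member meets the current space, then Lemma \ref{l:steer} gives a chord through it. Perform one more surgery along this chord, so thin that a cross section of the new horizon lies in the given open set. Choosing each $\mu$ small enough, we obtain (I1)--(I3). It remains to prove the three lemmas.

\section{Preliminaries}

\subsection{The Linearized Equation}\label{ss:lin}

Write $\delta^*Y$ for the symmetrized covariant derivative of a $1$-form, $\beta h=\dv h-\frac12d\tr h$, and $\Delta=\tr\nabla^2$. Let $\cL=\Delta+(\text{curvature})$ be the Lichnerowicz operator. Then
\begin{equation}\label{e:identities}
\Ric'(h)=-\tfrac12\cL h+\delta^*\beta h\,,\qquad 2\beta\delta^*Y=\Delta Y+\Ric(Y)\,,\qquad \beta\Ric'(h)=h*\nabla\Ric+\nabla h*\Ric\,.
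\end{equation}
Given an almost Ricci-flat metric $G$ on a compact domain, we will solve
\begin{equation}\label{e:nonlinear}
\Ric(G+h)+\delta_G^*Y=0\,,\qquad Y=0\ \text{ on the boundary}\,,
\end{equation}
with $h\in C^{3,\alpha}$ and $Y\in C^{2,\alpha}$. No boundary condition is imposed on $h$. The linearization is
\[
\cD(h,Y):=\Ric'(h)+\delta^*Y\,.
\]
We use three standard facts.

(a) Call $\cD$ \emph{$\Lambda$-onto} if every $F$ has a preimage of norm at most $\Lambda\|F\|$. By iteration, $\cD$ is $2\Lambda$-onto if every $F$ lies within $\frac12\|F\|$ of the image of an element of norm at most $\Lambda\|F\|$. Suppose $\cD$ is $\Lambda$-onto, $\mathcal Q(0)=0$, and $\mathcal Q$ is $\frac1{2\Lambda}$-Lipschitz on the ball of radius $2\Lambda\|F\|$. Then the same iteration solves $(\cD+\mathcal Q)(h,Y)=F$ in that ball.

(b) A solution of \eqref{e:nonlinear} satisfies $\beta_{G+h}\delta_G^*Y=0$, by the Bianchi identity. Pairing with $Y$ gives
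\[
\int|\nabla Y|^2\leq C\big(\|h\|_{C^2}+\sup|\Ric_G|\big)\int\big(|\nabla Y|^2+|Y|^2\big)\,.
\]
Hence $Y=0$, and $G+h$ is Ricci flat, if the factor in parentheses is small compared with $1$ and with the first Dirichlet eigenvalue.

(c) A Ricci-flat metric of class $C^{3,\alpha}$ becomes smooth in the interior after an arbitrarily $C^2$-small change by a diffeomorphism. To see this, take a smooth metric very close to it, and push forward by the harmonic diffeomorphism onto that metric which fixes the boundary. This map exists by the implicit function theorem, because the Dirichlet Laplacian on $1$-forms is invertible. In the resulting gauge the equation is elliptic with smooth coefficients; compare \cite{DK}.

\subsection{Solving on a Fixed Space}

We need to extend divergence free tensors. On a product $dt^2+g_0$, with $A,A'$ denoting directions along the second factor, extend a symmetric tensor $T$ from $t\geq0$ to $t<0$ by the Hestenes type reflection
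\begin{equation}\label{e:hestenes}
\big(T_{tt},\,T_{tA},\,T_{AA'}\big)(t):=\sum_{i=1}^4c_i\,\big(T_{tt},\,-i^{-1}T_{tA},\,i^{-2}T_{AA'}\big)(-t/i)\,,
\end{equation}
where $\sum_ic_i(-1/i)^j=1$ for $0\leq j\leq3$. This extension is bounded on $C^{1,\alpha}$. Its divergence is a similar reflection of $\dv T$, with factors $-i^{-1}$ and $i^{-2}$ on the two components. Since $\beta F=\dv(F-\frac12(\tr F)g)$, we extend a tensor $F$ by applying \eqref{e:hestenes} to its trace reversal. We call the result $\tilde F$.

The next lemma is close to the surjectivity results of Anderson \cite{An3}. We also need it for $\bar g+d\theta^2$, with tensors invariant under translations of $(\tau,\theta)$ and under $(\tau,\theta)\mapsto-(\tau,\theta)$.

\begin{lemma}\label{l:outer}
Let $\Omega$ be a slight enlargement of a static space, isotopic to $B$, whose outer boundary is smooth and transverse to the horizons. Then $\cD$ maps onto $C^{1,\alpha}(\Omega)$, both for $\bar g$ and for $\bar g+d\theta^2$.
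\end{lemma}

\begin{proof}
\emph{The range is closed.} Solve a Dirichlet problem for $Y$ and subtract $\delta^*Y$, so that we may assume $\beta F=0$. Enlarge $\Omega$ to $\Omega_\varepsilon$ by a Gaussian collar of width $\varepsilon$, and form $\tilde F$. On the collar, $\beta\tilde F$ is a sum of terms of the form $t\,\nabla F$ and of a $C^1$ tensor vanishing at $t=0$. Hence $\|\beta\tilde F\|_{C^\alpha}\leq C\varepsilon^{1-\alpha}\|F\|_{C^{1,\alpha}}$.

Using the Dirichlet problem on $\Omega_\varepsilon$, solve $-\frac12\cL h=\tilde F$ up to a smooth error of finite rank. By \eqref{e:identities}, the form $U=\beta h$ satisfies $\Delta U=-2\beta\tilde F$ up to a smooth error. So $U=U_1+U_2$, where $\|U_1\|_{C^{2,\alpha}}\leq C\varepsilon^{1-\alpha}\|F\|$ and $U_2$ is smooth on $\Omega$. Also $\Ric'(h)=F+\delta^*U$ on $\Omega$, up to a smooth error. For small $\varepsilon$, a Neumann series now gives a right inverse of $\cD$ modulo a smoothing operator. Therefore the range is closed. Moreover, a functional which annihilates both the range and all smooth tensors is zero.

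\emph{The annihilator is trivial.} Let a functional annihilate the range. On smooth tensors write it as $F\mapsto\langle\Xi,F-\frac12(\tr F)\bar g\rangle$, where $\Xi$ is a distribution on $\Omega_\varepsilon$ supported in $\Omega$. The linearized Einstein tensor is self-adjoint, so $\Ric'(\Xi)=0$. Solve $\Delta Y_1=2\beta\Xi$. Then $\Xi_1:=\Xi-\delta^*Y_1$ satisfies $\beta\Xi_1=0$ and $\cL\Xi_1=0$. It is therefore smooth, and analytic in harmonic coordinates \cite{DK}.

On the collar, $Y_2=-Y_1$ solves $\delta^*Y_2=\Xi_1$. This equation prolongs to a linear system of ordinary differential equations for $(Y_2,\nabla Y_2)$ along curves, with analytic coefficients. As for Killing fields \cite{No}, its solutions continue along every path. The complement of the horizons is simply connected, since we removed arcs of codimension at least three, and its intersection with the collar is connected. Thus $Y_2$ continues to an invariant solution away from the horizons. It extends across them by the same system, applied in the local models.

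It follows that $\Xi=\delta^*Y_3$, where $Y_3=Y_1+Y_2$ is supported in $\Omega$. Our functional is then $F\mapsto-\langle Y_3,\beta F\rangle$. Taking $F=\delta^*Y$ gives $\langle Y_3,\Delta Y\rangle=0$ for all smooth $Y$ vanishing on $\partial\Omega$. Such $\Delta Y$ are arbitrary on $\Omega$, so $Y_3=0$.
\end{proof}

\subsection{Collapsing the Torus}\label{ss:torus}

\begin{proof}[Proof of Lemma \ref{l:torus}]
We fill in primitive lattice vectors, in the spirit of Dehn filling \cite{An2}. For a large integer $q$ let $\Gamma=q^{-1}\Z^2$ in the $(\tau,\theta)$-plane. For each horizon, $\sigma_H=q^{-1}(\lfloor q\ell_H\rfloor,1)$ is primitive in $\Gamma$ and tends to $(\ell_H,0)$. Choose linear maps $A_H\to\mathrm{Id}$ with $A_H\sigma_H=(\ell_H,0)$. Using fixed cutoffs, choose $A:\Omega\to GL_2(\R)$ which equals $A_H$ near each $H$ and tends smoothly to the identity. Put
\[
G_q:=g+A^*(f^2d\tau^2+d\theta^2)\,.
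\]

Near $H$, the quotient of $G_q$ by $\Z\sigma_H$ is isometric to the local model times a line. The group $\Gamma/\Z\sigma_H\cong\Z$ acts on it by rotations combined with nontrivial translations of the line. So $G_q$ defines a smooth $n$-manifold with boundary, with a $T^2$-action whose orbits have diameter $O(1/q)$.

Use $A$ to identify invariant tensors for $G_q$ with those for $\bar g+d\theta^2$. Near the horizons the two equations \eqref{e:nonlinear} then agree, and elsewhere their coefficients converge smoothly as $q\to\infty$. Lemma \ref{l:outer} and facts (a)--(c) give smooth invariant Ricci-flat metrics whose $C^2$ distance from $G_q$ tends to zero. Their restrictions over $B$ are the required manifolds.
\end{proof}

\subsection{The Schwarzschild Metric}

Let $\Sigma^\lambda$ be the space of invariant $t$-independent tensors on $\cN$ which are $O(r^\lambda)$. On $\cN$ we have $\cL=\partial_t^2+L$. The operator $L$ acts on the $tt$, mixed and $NN$ components as the scalar Laplacian, the Laplacian on $1$-forms and the Lichnerowicz operator of $N$. For $1-k<\lambda<0$ we have the barrier
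\begin{equation}\label{e:barrier}
\Delta r^\lambda=\lambda r^{\lambda-2}\big(k-1+\lambda-\lambda r^{1-k}\big)\leq-c\,r^{\lambda-2}\,.
\end{equation}
With Kato's inequality and Schauder estimates, it shows that $\Delta:\Sigma^\lambda\to\Sigma^{\lambda-2}$ is an isomorphism, and likewise for the corresponding H\"older spaces. In particular, for $b\in\R^{k+1}$ there is a unique harmonic function $u_b$ with $u_b-\langle b,y\rangle\in\Sigma^{2-k}$. Put
\[
W_b:=\nabla^2u_b\in\Sigma^{-k}\,.
\]
This tensor is nonzero for $b\neq0$. Otherwise, by symmetry, $N$ would have $k+1$ independent parallel fields and be flat.

\begin{lemma}\label{l:schwarzschild}
\begin{enumerate}
\item The space of decaying solutions of $Lh=0$ is $E_0=\{W_b\}$.
\item For $1-k<\lambda<0$, the range of $L:\Sigma^\lambda\to\Sigma^{\lambda-2}$ is the $L^2$-orthogonal complement of $E_0$. On it, $L$ has a continuous linear right inverse.
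\item The eigentensors of $L$ with positive eigenvalue decay exponentially and span a finite dimensional space $E_+$. If $\phi\perp E_0\oplus E_+$, then $\langle-L\phi,\phi\rangle\geq c\int_N(|\nabla\phi|^2+r^{-2}|\phi|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is a form of the absence of static perturbations, compare \cite{IK}. We prove it with the conformal metric of Agostiniani--Mazzieri \cite{AM}. By \eqref{e:identities}, $LW_b=0$. Conversely, let $Lh=0$ with $h$ decaying. The maximum principle kills the $tt$ and mixed components, and also $\tr h$ and $\beta h$. Hence $\Ric'(h)=0$ on $N$. By \eqref{e:barrier} and the expansion of solutions of the Euclidean Poisson equation, $h=h_\infty r^{1-k}+O(r^{-k})$ for a constant matrix $h_\infty$. The divergence and trace conditions force $h_\infty=0$.

View $h$ as a variation $(\dot g,\dot f)$ of $g_N=g+f^2d\tau^2$, where $f=\sqrt\Theta$. The vector field $\dot f\,\nabla f/|\nabla f|^2$ is smooth and bounded on $N$. After subtracting the Lie derivative along it, we have $\dot f=0$ and $\dot g=O(r^{-1})$. In terms of $g_*=(1-f^2)^{2/(k-1)}g$ and $\varphi=\log\frac{1+f}{1-f}$, the static equations read
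\begin{equation}\label{e:cylinder}
\Ric_{g_*}=\coth\varphi\,\nabla^2\varphi+\tfrac1{k-1}\big(|d\varphi|^2g_*-d\varphi^2\big)\,,\qquad\Delta\varphi=0\,.
\end{equation}
The background is the cylinder $g_*=(k-1)^{-2}d\varphi^2+g_{S^k}$, $\varphi\geq0$. Bochner's formula gives
\[
\Delta|d\varphi|^2-\coth\varphi\,\langle d\varphi,d|d\varphi|^2\rangle=2|\nabla^2\varphi|^2\,.
\]
The right side has zero first variation. The variation of $|d\varphi|^2$ tends to zero at infinity. It vanishes at $\varphi=0$, because $h$ is smooth on $N$ and $\dot f=0$. By the maximum principle it vanishes identically, so $\dot g_*$ has no $\varphi\varphi$ component.

Remove the mixed components of $\dot g_*$ by a vector field tangent to the spheres, found by integrating from $\varphi=\infty$. This field is even in $\varphi$, and hence smooth on $N$, and it is bounded for $g_N$. Now $\dot g_*$ is a decaying family of tensors on $S^k$. Let $\psi=\partial_\varphi\dot g_*$. The equation $\Delta\varphi=0$ and the mixed part of \eqref{e:cylinder} show that $\psi$ is trace free and divergence free. Differentiating the tangential part of \eqref{e:cylinder} gives
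\[
(k-1)^2\big(\psi''+\coth\varphi\,\psi'\big)+\Delta_{S^k}\psi=\Big(2+\frac{(k-1)^2}{\sinh^2\varphi}\Big)\psi\,.
\]
Since $\psi$ vanishes at $\varphi=0$ and at infinity, $\psi=0$. Hence $\dot g_*=0$.

We have shown that $h=\delta^*Y$ with $Y$ bounded. As $\beta h=0$, the form $Y$ is harmonic, so it tends to a constant $b$ at infinity. Then $Y-du_b$ is harmonic and decays. It vanishes, and $h=W_b$.

(2) On the weighted H\"older spaces $L$ is a compact perturbation of $\Delta$, so it has index zero. Its kernel is $E_0$, and its range is orthogonal to $E_0$ by integration by parts. Elliptic regularity gives the statement in $\Sigma^\lambda$.

(3) The barrier \eqref{e:barrier} gives Hardy's inequality $\int r^{-2}|\phi|^2\leq C\int|\nabla\phi|^2$. The curvature of $N$ is $O(r^{-k-1})$, so the form $\langle-L\phi,\phi\rangle$ is a compact perturbation of $\int|\nabla\phi|^2$. Thus $E_+$ is finite dimensional, and its elements decay exponentially by the maximum principle. On the complement of $E_0\oplus E_+$ the form is nonnegative. A null vector there would be a decaying solution of $L\phi=0$, hence zero by (1). Compactness now gives coercivity.
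\end{proof}

\section{Step 1: The Gluing Block}

Fix a chord $\gamma$ and prolong it slightly. Choose $\Omega$ as in Lemma \ref{l:outer}, so that near the two ends of $\gamma$ its boundary consists of the slices $s=0$ and $s=s_1$. This is possible because both these slices and $\partial\D$ are transverse to $\gamma$. Fix a thin tube $|x|\leq\delta_0$ which avoids the horizons and meets $\Omega$ in $0\leq s\leq s_1$. Everything in this section is done on a slightly longer tube.

\begin{lemma}[Inductive Step 1]\label{l:approx}
There are curves $\gamma_\mu\to\gamma$ and metrics $G$, on the space with the tube $|x|<\mu$ around $\gamma_\mu$ removed, such that $G=\mu^{-2}\bar g$ for $|x|\geq\delta_0$. For $|x|\leq\delta_0$ the metric $G$ is smooth on $\cN$ and satisfies, with $b(s)=\nabla_x\log f(s,0)$,
\begin{enumerate}
\item $G=e^{2a}\big(g_\cN+2\mu\,u_b\,(g_N-k\,dt^2)+O(\mu^2r^2)\big)$,
\item $G-\mu^{-2}\bar g=O(r^{1-k})$ for $r\geq2$,
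\item $\Ric_G=O(\mu^{k/2-2}\,r^{-k/2-2})$.
\end{enumerate}
\end{lemma}

\subsection{Step 1.1: The Force on a Curve}

Let $c$ be any curve near $\gamma$, with geodesic curvature vector $\kappa(s)$ for $f^{-2}g$. Put
\[
\cF_1[c]:=\kappa-(k+1)b\,.
\]
Since $\hat g=f^{2k+2}\cdot f^{-2}g$, the equation $\cF_1[c]=0$ says that $c$ is a geodesic. In Fermi coordinates along $c$,
\[
\bar g=e^{2a}\Big(ds^2+d\tau^2+|dx|^2+2\langle b,x\rangle(d\tau^2+|dx|^2-k\,ds^2)-2\langle\cF_1,x\rangle ds^2+q(s,x)\Big)\,,
\]
where $q$ vanishes to second order at $x=0$. Let $\chi(r)$ be a cutoff which is zero for $r\leq2$ and one for $r\geq3$. Set
\[
G^0:=e^{2a}\Big(g_\cN+2\mu\,u_b(g_N-k\,dt^2)-2\mu\,u_{\cF_1}dt^2+\chi\,q(s,\mu y)\Big)\,,
\]
where the components of $q$ are now read in the frame $dt,d\tau,dy$. For a harmonic function $u$ on $N$ we have $\Ric'(u\,dt^2)=-\frac12\nabla^2u$ and $\Ric'(u\,g_N)=-\frac k2\nabla^2u$. The factor $e^{2a}$ and the dependence on $s=\mu t$ affect the Ricci curvature only at order $\mu^2$. Hence the Taylor series of $\Ric(G^0)$ in $\mu$, at fixed $(s,y)$, starts with $\mu W_{\cF_1}$.

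\subsection{Step 1.2: Corrections to High Order}

Say that a series $\sum\mu^jT_j(s)$ has \emph{order} $\lambda$ if each $T_j$ is a smooth function of $s$ with values in $\Sigma^{\lambda+j}$. Orders add under products. Differentiation lowers the order by one, since $\partial_t=\mu\partial_s$. For $r\geq3$, the difference $G^0-\mu^{-2}\bar g$ has order $1-k$. As $\bar g$ is Ricci flat, $\Ric(G^0)$ has order $-1-k$.

Let $J=\lfloor k/2\rfloor-2$, and consider
\[
G=G^0+e^{2a}\sum_{j=2}^J\mu^jh_j(s)\,,\qquad U=\beta_{G^0}(G-G^0)\,,\qquad \Phi=\Ric(G)-\delta^*_GU\,,
\]
with $h_j\in\Sigma^{j+1-k}$. Then $\Phi$ has order $-1-k$. Its coefficient of $\mu^j$ is $-\frac12Lh_j+F_j$, where $F_j\in\Sigma^{j-1-k}$ depends only on $c$ and on the $h_i$ with $i<j$. Let $W_{\cF_j[c]}$ be the orthogonal projection of $F_j$ to $E_0$. By Lemma \ref{l:schwarzschild}(2) we can choose $h_j$ so that the coefficient equals $W_{\cF_j[c]}$. Both $h_j$ and $\cF_j[c]$ depend smoothly on a finite jet of $c$ and on the frame. Taylor's theorem gives, on the tube $\mu r\leq\delta_0$,
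\begin{equation}\label{e:formal}
\Phi=\sum_{j=1}^J\mu^j\,W_{\cF_j[c]}+O(\mu^{J+1}r^{J-k})\,.
\end{equation}

\subsection{Finishing the Proof of Lemma \ref{l:approx}}

Take $c=\gamma_\mu$ to be the normal graph over $\gamma$ of $\mu\xi_1+\dots+\mu^{J-1}\xi_{J-1}$. The linearization of $\cF_1$ at $\gamma$ has the form $\xi\mapsto\xi''+(\text{lower order terms})$. It is surjective on an interval, by solving an initial value problem. So we may choose the $\xi_i$ successively to make $\sum_j\mu^j\cF_j[\gamma_\mu]=O(\mu^{J+1})$. By \eqref{e:formal}, $\Phi=O(\mu^{J+1}r^{J-k})$.

Expand $U=\sum\mu^jU_j$, with $U_j\in\Sigma^{j-k}$. The Bianchi identity gives $\beta_G\delta_G^*U=-\beta_G\Phi$. Thus, up to order $J$, the first nonzero $U_j$ would be a decaying harmonic $1$-form. There is none. Hence $U=O(\mu^{J+1}r^{J+1-k})$, and
\[
\Ric(G)=O(\mu^{J+1}r^{J-k})\,.
\]
This gives (3), and (2) holds by construction. Since $\cF_1[\gamma_\mu]=O(\mu)$, we also get (1). Finally, cut off $G-\mu^{-2}\bar g$ on $\delta_0/2\leq|x|\leq\delta_0$. This adds $O(\mu^{k+1})$ to the Ricci curvature where $r\sim\mu^{-1}$, which is allowed by (3). \qed

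\section{Step 2: Solving the Einstein Equation}

Move $\Omega$ by diffeomorphisms, converging smoothly to the identity, which carry the Fermi coordinates of $\gamma$ to those of $\gamma_\mu$. The moved domains contain a fixed neighborhood of $B$. By (a), Lemma \ref{l:outer} holds on them with a uniform constant. Let $\Omega_\mu$ be the moved domain with the new tube removed, equipped with $G$.

Extend $r$ to a function on $\Omega_\mu$ which is comparable to $\mu^{-1}$ outside the tube. Let $\|T\|_{j,\lambda}$ be the supremum of $r^{-\lambda}$ times the scale invariant $C^{j,\alpha}$ norm of $T$ on balls of radius comparable to $r$. Away from the horizons we unwrap the $\tau$-circle, so these balls have uniformly bounded geometry. We use the norms
\[
\|F\|:=\|F\|_{1,-k/2-2}\,,\qquad \|(h,Y)\|:=\|h\|_{3,-k/2}+\|Y\|_{2,-k/2-1}\,.
\]

\begin{lemma}\label{l:linear}
For small $\mu$, the operator $\cD$ on $\Omega_\mu$ is $C\mu^{-7}$-onto.
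\end{lemma}

We work on the tubes
\[
T_i:=\{\,r\leq i\delta/\mu\,,\ -i\delta\leq s\leq s_1+i\delta\,\}\,,\qquad 1\leq i\leq6\,,
\]
which protrude from $\Omega_\mu$. The small number $\delta$ is fixed before $\mu$. In Steps 2.1 and 2.2, constants written $C$ do not depend on $\delta$.

\subsection{Step 2.1: Solving Along the String}

\begin{lemma}\label{l:string}
If $\delta$ is small and $\|F\|\leq1$ on $T_5$, then there is a solution of $\cL_Gh=F$ on $T_5$ with $\|h\|_{3,-k/2}\leq C_\delta\,\mu^{-5/2}$ on $T_4$.
\end{lemma}

\begin{proof}
Write $\cL_G(e^{2a}h)=(\partial_t^2+L+\mathcal P)h$. By Lemma \ref{l:approx}(1),
\[
\mathcal P=\mu P(s)+\sum_{i\leq2}O(\mu^2r^i)*\nabla^i\,,\qquad P(s)=\sum_{i\leq2}O(r^{i-1})*\nabla^i\,.
\]
For fixed $s$, the operator $P(s)$ commutes with translation in $t$, and it is linear in $(a'(s),b(s))$. The isometry $(t,y)\mapsto(-t,-y)$ reverses the sign of $(a',b)$, and hence of $P$. It also reverses the sign of every element of $E_0$. Therefore $P(s)E_0\perp E_0$. By Lemma \ref{l:schwarzschild}(2), there are $\widetilde W_\xi(s)\in\Sigma^{2-k}$, linear in $\xi\in\R^{k+1}$, with $L\widetilde W_\xi=-P(s)W_\xi$.

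Let $t_0$ be the left end of $T_5$. For a large constant $K$, put
\[
|F|_K:=\|e^{-K\mu(t-t_0)}\,rF\|_{L^2(T_5)}\,.
\]
The exponential weight is bounded below by a constant depending only on $K$. Extend $F$ by zero, and split it on each slice as $F=W_{\zeta(t)}+F_++F_\perp$, according to $E_0$, $E_+$ and their complement. These projections are bounded in $|\cdot|_K$. Solve
\[
\xi_{tt}=\zeta\,,\qquad \upsilon_{tt}+L\upsilon=F_+\,,\qquad(\partial_t^2+L)\phi=F_\perp\,.
\]
The first two equations are finite systems of ordinary differential equations, which we solve with zero Cauchy data at $t_0$. The second is a system of harmonic oscillators. Young's inequality gives, in the exponentially weighted $L^2$ norm in $t$,
\begin{equation}\label{e:volterra}
\|\xi_{tt}\|+K\mu\|\xi_t\|+(K\mu)^2\|\xi\|+K\mu\big(\|\upsilon\|+\|\upsilon_t\|+\|\upsilon_{tt}\|\big)\leq C|F|_K\,,
\end{equation}
with $C$ independent of $K$. The third equation is solved on all of $\cN$ by Lemma \ref{l:schwarzschild}(3) and Lax--Milgram. Interior estimates at scale $r$ then give $\sum_{i\leq2}\|r^{i-1}\nabla^i\phi\|_{L^2}\leq C_K|F|_K$.

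Put $h=W_\xi+\mu\widetilde W_\xi+\upsilon+\phi$. By the choice of $\widetilde W$, the terms of size $\mu|\xi|$ cancel, and
\[
\big|(\partial_t^2+L+\mathcal P)(W_\xi+\mu\widetilde W_\xi)-W_\zeta\big|\leq Cr^{4-k}\big(\mu|\xi_{tt}|+\mu|\xi_t|+\mu^2|\xi|\big)\,.
\]
By \eqref{e:volterra}, $|\mathcal P\upsilon|_K\leq CK^{-1}|F|_K$. Since $\mu r\leq5\delta$, we also have $|\mathcal P\phi|_K\leq C_K\delta|F|_K$. The total error is therefore at most
\[
(C\mu+CK^{-1}+C_K\delta)\,|F|_K\,.
\]
Choose $K$, then $\delta$, then $\mu$, so that this is at most $\frac12|F|_K$. Iteration gives an exact solution with $\|r^{-1}h\|_{L^2}\leq C\mu^{-2}\|rF\|_{L^2}$.

If $\|F\|\leq1$, then $\|rF\|_{L^2}\leq C\mu^{-1/2}$. A ball of radius comparable to $r$ has volume comparable to $r^{k+2}$. Interior estimates on such balls turn the $L^2$ bound into the asserted one.
\end{proof}

\subsection{Step 2.2: Controlling the Gauge Term}

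Let $\|F\|\leq1$ on $\Omega_\mu$. For small $\delta$, the barrier \eqref{e:barrier} with $\lambda=-k/2-1$ remains valid for $G$ on $T_6$. It also absorbs the term $\Ric_G$, by Lemma \ref{l:approx}(3). Hence we can solve $\beta\delta^*Y=\beta F$ on $T_6\cap\Omega_\mu$ with zero boundary values, and $\|Y\|_{2,-k/2-1}\leq C$ on $T_5\cap\Omega_\mu$. The tensor $F_0=F-\delta^*Y$ satisfies $\beta F_0=0$.

Extend $F_0$ across both ends by \eqref{e:hestenes}, to a tensor $\tilde F_0$ on $T_5$. Within distance $C\delta/\mu$ of an end, $G$ differs from a constant multiple of $g_\cN$ by $O(\delta)$. Therefore
\[
\|\tilde F_0\|\leq C\,,\qquad\|\beta\tilde F_0\|_{0,-k/2-3}\leq C\delta\,.
\]
Use Lemma \ref{l:string} to solve $-\frac12\cL h=\tilde F_0$, and put $U=\beta h$. Then
\begin{equation}\label{e:gauge_error}
\cD(h,Y)=F+\delta^*U\qquad\text{on }T_4\cap\Omega_\mu\,.
\end{equation}
Apply $\beta$ to $\Ric'(h)=\tilde F_0+\delta^*U$ and use \eqref{e:identities}. The terms containing $\Ric_G$ have norm at most $C_\delta\,\mu^{k/2-2-5/2}$. So $\|\Delta U\|_{0,-k/2-3}\leq C\delta$ on $T_4$, once $\mu$ is small.

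Write $U=U_1+U_2$, where $U_1$ vanishes on $\partial T_4$ and $\Delta U_2=0$. The barrier gives $\|U_1\|_{2,-k/2-1}\leq C\delta$ on $T_3$. The function $|U_2|$ is subharmonic, and it is at most $C_\delta\,\mu^{-5/2}r^{-k/2-1}$. We use the mean value inequality of Li--Schoen \cite{LS}: on a ball of radius $R$ with $\Ric\geq-R^{-2}$, a nonnegative subharmonic function is bounded at the center by a dimensional constant times its average. Taking $R$ comparable to $\delta/\mu$, we get
\[
\|U_2\|_{2,0}\leq C_\delta\,\mu^{-5/2}\mu^{k/2+1}\qquad\text{on }T_2\,.
\]

Now cut off $(h,Y)$ between $r=\delta/\mu$ and $r=2\delta/\mu$. By \eqref{e:gauge_error} we obtain a pair on $\Omega_\mu$, of norm at most $C_\delta\,\mu^{-5/2}$, whose image under $\cD$ is $F+F'+F''$ with
\begin{equation}\label{e:two_errors}
\|F'\|\leq C\delta\leq\tfrac14\,,\qquad\|F''\|_{1,0}\leq C_\delta\,\mu^{k/2-2}\,.
\end{equation}
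Here $F'$ comes from $U_1$. The term $F''$ collects the contribution of $U_2$, the cutoff errors, and the part of $F$ in $r\geq\delta/\mu$. From now on $\delta$ is fixed.

\subsection{Step 2.3: Solving Away from the String}

The tensor $\chi F''$ vanishes near the new horizon, so it can be regarded as a tensor on the original space. Its $C^{1,\alpha}$ norm for $\bar g$ is at most $C\mu^{-4}\mu^{k/2-2}$. Apply Lemma \ref{l:outer} to $-\chi F''$, rescale the solution, and multiply it by $\chi$. This gives a pair $(h',Y')$ on $\Omega_\mu$ with
\[
\|h'\|_{3,0}+\|Y'\|_{2,0}\leq C\mu^{k/2-6}\,,\qquad\text{and hence}\qquad\|(h',Y')\|\leq C\mu^{-7}\,.
\]
By Lemma \ref{l:approx}(2),
\[
\|\cD(h',Y')+F''\|_{1,1-k}\leq C\mu^{k/2-6}\,.
\]
Since $1-k\leq-k/2-2$, this error tends to zero in the norm $\|\cdot\|$. Together with \eqref{e:two_errors}, we have solved $\cD(h,Y)=F$ up to an error of norm at most $\frac12$. Fact (a) proves Lemma \ref{l:linear}. \qed

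\subsection{Finishing the Proof of Lemma \ref{l:surgery}}

We have $\|\Ric_G\|\leq C\mu^{k/2-2}$. The nonlinear part of \eqref{e:nonlinear} is $C\rho$-Lipschitz on the ball of small radius $\rho$. Since $k\geq40$, we have $\mu^{-14}\mu^{k/2-2}\to0$. So (a) gives a solution with
\[
\|(h,Y)\|\leq C\mu^{k/2-9}\leq C\mu^{11}\,.
\]
The first Dirichlet eigenvalue of $\Omega_\mu$ is at least $c\mu^2$. Indeed, this is the rescaled Poincar\'e inequality of a fixed domain outside the tube, and it extends to the tube by integrating outward along radial lines. By (b), $G+h$ is Ricci flat. Make it smooth by (c), and put $\bar g_\mu=\mu^2(G+h)$. Statements (1) and (2) follow from Lemma \ref{l:approx} and the bound on $h$.

It remains to check Definition \ref{d:small}. We have $g_\mu\geq(1-o(1))g$. For $r\geq\mu^{-1/2}$ this follows from (1) and (2). For smaller $r$ it follows from (2) and $\Theta^{-1}dr^2+r^2g_{S^k}\geq|dy|^2$. This gives the lower bound on $d_\mu$.

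For the upper bound, fix a small $\rho>0$. Any point can be moved to the compact set $\{|x|\geq\rho\}$ along a path of length $C\rho$. Take a finite $\rho$-net of this set, and join its points by almost minimizing curves which avoid $\gamma$. By (1), $d_\mu\leq d+C\rho$ for small $\mu$. Since $\rho$ is arbitrary, $d_\mu\leq d+o(1)$.

Next let $Q$ be the $\rho$-neighborhood of $\gamma$, with $\nu(Q)\leq\eta$, and let $z\notin Q$. For points within distance $\rho/2$ of $z$, the bound $d_\mu\leq(1+\eta)d$ follows from (1). For all other points it follows from $d_\mu\leq d+o(1)$.

The density of $\nu_\mu$ is bounded in the tube and converges away from $\gamma$, so $\|\nu_\mu-\nu\|\to0$. Finally,
\[
|\Rm_{\bar g_\mu}|\leq|\Rm_{\bar g}|+o(1)+C\mu^{k-1}|x|^{-k-1}\,,
\]
where the last term occurs only in the tube. Its $p$-th power has integral at most $C\mu^{k+1-2p}|\log\mu|$. This tends to zero because $2p<n-3=k+1$. \qed

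\section{Step 3: Steering Chords}

In this section, lengths and angles of vectors refer to $\hat g$. For unit vectors $e,v$ at one point, put $R_ev:=2\langle v,e\rangle e-v$.

\subsection{Step 3.1: Strings as Mirrors}

\begin{lemma}\label{l:mirror}
Let $z$ be an interior point of a chord $\gamma$, with unit tangent $e$. Let $\sigma$ be an embedded curve which meets $\gamma$ only at $z$, and which consists of a geodesic arriving at $z$ with velocity $v$ followed by one leaving with velocity $w=R_ev$. Assume $0<|\langle v,e\rangle|<1$. Then there are embedded geodesics of $\cS_\mu$ which converge to $\sigma$ uniformly, and in $C^1$ away from $z$.
\end{lemma}

\begin{proof}
Multiply $\hat g$ by a constant so that it is Euclidean at $z$ in the coordinates $(s,x)$. Then
\[
v=(\cos\vartheta,-\omega\sin\vartheta)\,,\qquad w=(\cos\vartheta,\omega\sin\vartheta)\,,
\]
with $\omega\in S^k$, $\sin\vartheta>0$ and $\cos\vartheta\neq0$. By Lemma \ref{l:surgery}(2), the rescalings of $\hat g_\mu$ about $z$ converge in $C^2$, on compact subsets of $\{r>1\}$, to $\Theta^k(dt^2+\Theta^{-1}dr^2+r^2g_{S^k})$. This metric has a geodesic in the half plane $y\in\R_+\omega$ with
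\[
\Theta^k\,\dot t=\cos\vartheta\,,\qquad\Theta^{k-1}\,\dot r^2=1-\Theta^{-k}\cos^2\vartheta\,.
\]
It arrives from infinity with velocity $v$, turns where $\Theta^k=\cos^2\vartheta$, and leaves with velocity $w$.

Let $\sigma_\mu$ be the geodesic of $\cS_\mu$ which has, at time zero, the rescaled position and direction of this turning point. Fix a large $R$. For small $\mu$, at time $R\mu$ its velocity is close to $w$, and $x/(R\mu)$ is close to $\omega\sin\vartheta$. The errors tend to zero as $R\to\infty$.

On $2\mu\leq|x|\leq\delta_0$ the Christoffel symbols of $\hat g_\mu$ are at most $C(1+\mu|x|^{-2})$. While the velocity stays close to $w$, we have $|x|\geq cu$ at time $u$. So the velocity changes by at most $C(u+R^{-1})$ on $[R\mu,u]$, and it does stay close to $w$ up to a fixed time. Let $\mu\to0$ and then $R\to\infty$. By Lemma \ref{l:surgery}(1), every limit is a geodesic of $\cS$ which leaves $z$ with velocity $w$. The convergence continues along the rest of $\sigma$, which avoids $\gamma$. Negative times are treated in the same way.

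Near $z$ the coordinate $s$ is strictly monotone along $\sigma_\mu$. As $\sigma$ is embedded, so is $\sigma_\mu$.
\end{proof}

\subsection{Step 3.2: The Hull Stays Full}

We will repeatedly use the following observation. If $z$ lies on a side and we turn the side about $z$, then the directions for which it meets a given curve away from $z$ form a null set. This holds because the exponential map at $z$ is a local diffeomorphism along the side.

\begin{proof}[Proof of Lemma \ref{l:steer}(1)]
The level sets of a function have second fundamental form for $\hat g$ equal to a positive multiple of
\begin{equation}\label{e:second_form}
\mathrm{II}_g+k\,(\partial_{\mathbf n}\log f)\,g\,,
\end{equation}
where $\mathbf n$ is the unit normal in the increasing direction. For the distance to a horizon, the first term is bounded and the second tends to $+\infty$ at the horizon. So \eqref{e:second_form} is positive on a collar of each old horizon, and this collar can be chosen independently of $\mu$.

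The same argument applies to the function $r$ near $r=1$. For larger $r$, the value of \eqref{e:second_form} along $S^k$ in the model is $r^{-1}\sqrt\Theta+k\,\partial_r\sqrt\Theta\geq c/r$. By Lemma \ref{l:surgery}(2), it stays positive for $\cS_\mu$ as long as $\mu r$ is less than a small constant. Thus each horizon of $\cS_\mu$ has a collar, of width independent of $\mu$, with a function $\rho$ increasing away from the horizon, such that every level set of $\rho$ has at every point a tangent direction in which $\mathrm{Hess}_{\hat g_\mu}\rho>0$.

Consider first the compact set obtained by deleting the inner halves of these collars. An interior point $z$ of this set belongs to the hull of $\cS$, by virtue of a finite system of sides. By the observation above and induction on the index $i$ of $Z_i$, we may choose these sides to avoid $\gamma$. If instead $z$ lies on $\partial\D$, join it by a short transverse side to an interior point, and use such a system for that point.In both cases the system persists under $C^2$-small changes of the metric near it, and it serves all nearby interior points. By compactness, for small $\mu$ the hull of $\cS_\mu$ contains every interior point of our compact set.

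Suppose that some interior point of a collar is not in the hull. Let $z$ maximize $\rho$ on the closure of the set of such points. There is a short geodesic through $z$ on whose two ends $\rho>\rho(z)$. The same holds for geodesics through nearby points in nearby directions. Stop them if they reach $\partial\D$, which they do transversally for almost every direction. The resulting sides have their ends in the hull or on $\partial\D$. So all interior points near $z$ are in the hull, a contradiction.
\end{proof}

\subsection{Step 3.3: Planning the Reflections}

A \emph{polygon} is a concatenation of sides which begins and ends on $\partial\D$, and whose corners are interior points with turning angle in $(0,\pi)$. At a corner with incoming and outgoing velocities $v$ and $w$, the \emph{bisector} is $e=(v+w)/|v+w|$. Thus $w=R_ev$. A \emph{guide} for this corner is a polygon which passes through it, inside one of its own sides, in the direction $\pm e$.

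A \emph{plan} consists of a root polygon, a guide for each of its corners, a guide for each corner of these guides, and so on, with finitely many polygons in all. The plan is \emph{embedded} if its sides meet only as prescribed, that is, only at a corner and only among the three sides belonging to that corner.

Mark a point inside a side of the root polygon, and mark each guide at the corner it serves. Traverse each polygon away from its mark. The plan is then determined by the unit vector at the root mark, the lengths up to the successive corners, and the outgoing direction at each corner. These parameters can be varied freely in an open set. Let $\cV$ be the set of root vectors of plans. It is open and invariant under $v\mapsto-v$.

\begin{lemma}\label{l:plan}
If $\cS$ is full, then every nonempty open set of interior points meets the root polygon of an embedded plan.
\end{lemma}

\begin{proof}
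\emph{Existence.} Suppose $e,v\in\cV$ lie over the same point and $0<|\langle e,v\rangle|<1$. We claim that $R_ev\in\cV$. Take a very short side in the direction $R_ev$, and put corners at its two ends with bisectors close to $\pm e$. The new directions at these corners are close to $v$. As $\cV$ is open, the bisectors have guides. For the same reason we can continue with the forward half of a plan at one end, and with the backward half of a plan at the other. This proves the claim.

Along a great circle, $R_ev$ has angular coordinate $2e-v$. So if $\cV$ contains an open arc of a great circle, it also contains the concentric arc of three times the length. Hence $\cV$ contains every unit vector at a point as soon as it contains one.

Now suppose that $\cV$ contains all unit vectors over $Z_i$, and take a side with ends in $Z_i\cup\partial\D$. At an end in $Z_i$ we may turn through any corner. This corner has a guide, and we can continue with half of a plan. So the tangent vectors of the side lie in $\cV$, and $\cV$ contains all unit vectors over $Z_{i+1}$. As $\cS$ is full, $\cV$ contains every unit vector at every interior point.

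\emph{General position.} We show that almost every plan near a given one is embedded. At a corner $z$, two sides are \emph{born}: the outgoing side, with direction $w$, and the marked side of the guide, with direction $e$. For fixed $v$, the map $w\mapsto e$ is a local diffeomorphism. By induction from the root, $(z,v,w)$ is a submersive function of the parameters. So is $(z,e,w)$.

Take two distinct sides $\sigma$ and $\sigma'$, slightly prolonged. If they are born at the same corner $z$, then we can turn $\sigma$ about $z$ with $\sigma'$ fixed, by the submersion property. Otherwise, label them so that $\sigma$ is born at a corner $z$ and $\sigma'$ does not depend on the outgoing direction at $z$. Again we can turn $\sigma$ with $\sigma'$ fixed. By the observation of Step 3.2 and Fubini's theorem, $\sigma\cap\sigma'\subseteq\{z\}$ for almost every plan.

In particular, distinct sides share no arc. Sliding $z$ along the side which arrives there now shows that, for almost every plan, $z\notin\sigma'$ unless $\sigma'$ is one of the three sides at $z$.
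\end{proof}

\subsection{Finishing the Proof of Lemma \ref{l:steer}}

Take an embedded plan whose root polygon meets $O$. From now on we allow its sides to have conjugate points, and we argue by induction on the total number of corners. If there is none, the root polygon is the required chord.

Otherwise, some corner $z$ has a guide $\gamma$ with no corners. Then $\gamma$ is a chord, and it meets the rest of the plan only at $z$. Apply Lemma \ref{l:surgery} along $\gamma$ and discard this guide. By Lemma \ref{l:mirror}, the two sides at the corner $z$ can be replaced by one embedded geodesic of $\cS_\mu$, which is $C^1$-close to them away from $z$.

The remainder of the plan is attached to these two sides only at their far ends and, if they carry the mark of a guide, at that mark. Rebuild the plan outward from the corresponding points of the new geodesic. At a corner where one of the two velocities is known, choose the other close to its old value, and start the guide along the bisector. At a corner where the direction $e$ of the guide is known, choose $v$ close to its old value and put $w=R_ev$. The plan is a tree, so these choices never conflict.

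All the other sides lie away from $\gamma$, where $\hat g_\mu\to\hat g$ in $C^2$. Hence, for small $\mu$, we obtain an embedded plan in $\cS_\mu$ with one corner fewer, whose root polygon still meets $O$. This completes the induction, and with it the proof of Theorem \ref{t:main}. \qed

\end{document}
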